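\documentclass[10pt]{article}
\usepackage[a4paper,margin=2.8cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage{mathptmx}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cZ}{\mathcal{Z}}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\diam}{diam}

\title{\bfseries Kesten's recurrence problem for group extensions\\ and normal subgroups of divergence type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{quote}
\small\noindent\textbf{Abstract.} By a theorem of Varopoulos, a finitely generated group which carries a recurrent random walk is virtually $\Z^d$ with $d\le 2$. We prove the same for recurrent group extensions of arbitrary topological Markov chains, which confirms a conjecture of Jaerisch. The potential only needs to have bounded distortion. As a consequence, the conclusion also holds for quotients by normal subgroups of divergence type in groups acting properly with a contracting element. For more regular potentials, we obtain a recurrence criterion for extensions by Schreier graphs. It implies that the geodesic flow on any cover of a closed manifold of variable negative curvature is ergodic if and only if Brownian motion on the cover is recurrent.

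\smallskip
\noindent\textbf{Keywords.} Recurrent group, Group extension, Topological Markov chain, Divergence type, Geodesic flow\\
\textbf{MSC 2020.} 37A50, 37D35, 37D40, 20F65
\end{quote}

\section{Introduction and statement of main results}

Our starting point is a pair of classical recurrence theorems, one for random walks and one for geodesic flows. Kesten asked which countable groups carry an irreducible recurrent random walk. By the work of Varopoulos (\cite{Va}, see also \cite[\S3]{Wo}), these are the groups all of whose finitely generated subgroups are virtually $\Z^d$ with $d\le2$. We call such groups \emph{recurrent}. In geometry, the theorem of Hopf, Tsuji and Sullivan (\cite{Su}) says that the geodesic flow of a hyperbolic manifold is ergodic for the Liouville measure if and only if Brownian motion is recurrent. Hence a normal cover of a closed hyperbolic manifold has an ergodic geodesic flow precisely when its deck group is recurrent; see \cite{BM} for recent results on subgroups of lattices. This argument passes through the Laplacian. In variable curvature it applies to the harmonic measure class (\cite{Kai}), which is in general singular to the Liouville measure. For abelian deck groups, Rees (\cite{Re}) and Guivarc'h (\cite{Gu}) developed a dynamical approach.

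Both situations are modelled by group extensions
\[ T:\Sigma\times G\to\Sigma\times G,\qquad (x,g)\mapsto(\theta x,g\psi(x)) \]
of a topological Markov chain $(\Sigma,\theta)$ with a potential $\varphi$. Stadlbauer (\cite{St}) carried Kesten's amenability criterion over to this setting. Jaerisch (\cite{Ja}) then showed that $G$ is amenable whenever the extension is recurrent for a H\"older continuous potential. He proved that $G$ is even a recurrent group if the potential is locally constant, and conjectured that this holds for all H\"older potentials.

The corresponding question in geometry concerns an infinite normal subgroup $N$ of a discrete group of isometries $\Gamma$ such that the Poincar\'e series of $N$ diverges at its exponent of convergence $\delta(N)$. In this case $\delta(N)=\delta(\Gamma)$. This was shown by Matsuzaki, Yabuki and Jaerisch (\cite{MYJ}) for Gromov hyperbolic spaces, and by Coulon (\cite{Co}) in the presence of a contracting element. It follows from \cite{CDS,CDST} that $\Gamma/N$ is amenable if the space is hyperbolic and the action is strongly positively recurrent.

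Our first result, Theorem \ref{theo:main}, proves Jaerisch's conjecture: \emph{if a topologically transitive $G$-extension is recurrent, then $G$ is a recurrent group.} The alphabet may be infinite, and we assume neither symmetry nor big images. Moreover, H\"older continuity is replaced by bounded distortion. This is what makes the result applicable in coarse geometry, and Theorem \ref{theo:divergence} states that \emph{$\Gamma/N$ is recurrent whenever $\Gamma$ acts properly with a contracting element and $N$ is an infinite normal subgroup of divergence type.} No finiteness condition on the action is needed. The theorem covers all non-elementary Kleinian groups, word metrics on hyperbolic and relatively hyperbolic groups, rank one actions on CAT(0) spaces, and mapping class groups acting on Teichm\"uller space.

For potentials with summable variations we also treat non-normal covers. Theorem \ref{theo:schreier} shows that an extension with zero drift and finite second moment is recurrent if and only if the underlying Schreier graph is. This yields Theorem \ref{theo:flow}: \emph{on every cover of a closed, negatively curved manifold, the geodesic flow is ergodic for the Liouville measure if and only if Brownian motion is recurrent.} We do not know whether Theorem \ref{theo:schreier} holds under bounded distortion alone.

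The proofs develop the key idea of \cite[Lemma 5.3]{St}, which goes back to Day (\cite{Day}). Since $\ell^2(G)$ is uniformly rotund, a function whose norm is nearly preserved by the transfer operator is nearly invariant, and the distortion of the potential can be absorbed into the gain from rotundity. For recurrence one needs this with the diffusive rate. We obtain it by a martingale argument which passes from time $n$ to time $n/2K$ and loses a factor that does not depend on $K$ (Lemma \ref{lem:scale}). We then conclude by a Nash inequality in the form of Coulhon and Saloff-Coste (\cite{CS}). The geometric coding rests on the standard paths of Bestvina, Bromberg, Fujiwara and Sisto (\cite{BBFS}).

\section{Topological Markov chains and group extensions}

We write $a\ll b$ if $a\le cb$ for a constant $c$, and $a\asymp b$ if $a\ll b\ll a$. Let $(\Sigma,\theta)$ be a one-sided topological Markov chain over a countable alphabet, let $\varphi:\Sigma\to(0,\infty)$, and set $\Phi_n:=\prod_{k<n}\varphi\circ\theta^k$. We say that $\varphi$ has \emph{bounded distortion} if $\Phi_n(x)\asymp\Phi_n(y)$, uniformly in $n$, whenever the first $n+1$ letters of $x$ and $y$ agree. This holds if $\log\varphi$ is locally H\"older continuous or has summable variations.

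Let $G$ be a countable group, let $\psi:\Sigma\to G$ depend only on the first letter, and assume that the extension $T$ is topologically transitive. Fix a letter $a$, and let $\cZ_n$ be the sum of $\Phi_n(x)$ over all $x$ which begin with $a$ and satisfy $T^n(x,\id)=(x,\id)$. The Gurevi\v{c} pressure of $T$ is $P:=\limsup_n\frac1n\log\cZ_n$. Following \cite{Sa}, the extension is called \emph{recurrent} if $P$ is finite and $\sum_ne^{-nP}\cZ_n=\infty$.

It is convenient to pass to full shifts. For a countable set $I$, let $I^*$ be the monoid of finite words over $I$, and let $|u|$ be the length of $u\in I^*$. A \emph{weight} with constant $C\geq1$ is a function $w:I^*\to(0,\infty)$ with $w(\emptyset)=1$ and
\begin{equation}\label{eq:weight}
C^{-1}w(u)w(v)\le w(uv)\le Cw(u)w(v)\qquad(u,v\in I^*).
\end{equation}
Given a homomorphism $\psi:I^*\to G$, a \emph{loop} is a word $u$ with $\psi(u)=\id$. Let $z_n(w)$ be the total weight of the loops of length $n$. We call $(w,\psi)$ a \emph{recurrent pair} if $\psi$ is onto, the sequence $(z_n(w))$ is bounded, and $\sum_nz_n(w)=\infty$.

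\begin{lemma}\label{lem:limit}
If $w$ is a pointwise limit of weights $w_t$ with a common constant $C$ and $\sum_nz_n(w_t)<\infty$, then $z_n(w)\le C$ for all $n$.
\end{lemma}

\begin{proof}
We have $z_{kn}(w_t)\ge(z_n(w_t)/C)^k$ for all $k$, so $z_n(w_t)\le C$. Now apply Fatou's lemma.
\end{proof}

\begin{lemma}\label{lem:induce}
If $G$ admits a topologically transitive extension which is recurrent for a potential of bounded distortion, then $G$ admits a recurrent pair.
\end{lemma}

\begin{proof}
Let $I$ be the set of admissible words which begin with $a$, contain no other $a$, and can be followed by $a$. Multiplying the values of $\psi$ along a word defines a homomorphism $I^*\to G$, which is onto by transitivity. If $u\in I^*$ has length $l\geq1$ in the original alphabet, set $w_t(u):=e^{-tl}\Phi_l(uuu\ldots)$. By bounded distortion, these are weights with a common constant, and $\sum_{n\geq1}z_n(w_t)=\sum_{l\geq1}e^{-tl}\cZ_l$. This sum is finite for $t>P$ and infinite for $t=P$. By Lemma \ref{lem:limit}, the pair $(w_P,\psi)$ is recurrent.
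\end{proof}

\section{Recurrent pairs and stationary processes}

Let $(\xi_n)_{n\in\Z}$ be a stationary process with values in $I$, and set $\mu[u]:=\Prob(\xi_1\ldots\xi_n=u)$ for $u\in I^n$. The process is \emph{quasi-Bernoulli} with constant $C$ if $u\mapsto\mu[u]$ is a weight with constant $C$. We write
\[ \psi_{k,l}:=\psi(\xi_{k+1}\ldots\xi_l),\qquad p_n(g):=\Prob(\psi_{0,n}=g). \]
The definition of a recurrent pair only constrains the loops, so the total weight of $I^n$ might even be infinite. For H\"older potentials, Jaerisch (\cite{Ja}) corrects this by a homomorphism $G\to(0,\infty)$. For us a function which is multiplicative up to constants is enough.

\begin{proposition}\label{prop:process}
If $(w,\psi)$ is a recurrent pair, then there is a quasi-Bernoulli process with values in $I$ such that $\sum_np_n(\id)=\infty$.
\end{proposition}

\begin{proof}
\textsc{Step 1.} For $0<s<1$, the weight $w_s(u):=s^{|u|}w(u)$ has the same constant $C$ as $w$. Let $R_s(g)$ be the total $w_s$-weight of $\psi^{-1}(g)$, and let $F_s(g)$ be that of the words in $\psi^{-1}(g)$ which have no proper prefix in $\psi^{-1}(g)$. Thus $F_s(\id)=1$, and $R_s:=R_s(\id)$ is finite and tends to infinity as $s\to1$. Splitting a word at its first visit to $g$ gives
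\begin{equation}\label{eq:first}
R_s(gh)\ge C^{-1}F_s(g)R_s(h),\qquad C^{-1}F_s(g)R_s\le R_s(g)\le CF_s(g)R_s .
\end{equation}
Hence $F_s(gh)\ge C^{-3}F_s(g)F_s(h)$. The case $h=g^{-1}$ shows that the increasing limit $F:=\lim_{s\to1}F_s$ is finite, and $F$ satisfies the same inequality.

\textsc{Step 2.} We prove the reverse inequality. Let $g\ne\id$, and fix a loop $v$ which has a prefix in $\psi^{-1}(g)$. Let $L$ be the set of loops without such a prefix. For $u_1,\dots,u_k\in L$, the word $u_1vu_2v\ldots u_kv$ determines $u_1$ through its first visit to $g$, and then inductively all $u_j$. So $R_s\ge(C^{-2}w_s(L)w_s(v))^k$ for all $k$, which forces $w_s(L)\le C^2/w_s(v)$. All other loops visit $g$, and therefore
\[ R_s\le C^2/w_s(v)+C^2F_s(g)F_s(g^{-1})R_s. \]
Dividing by $R_s$ and letting $s\to1$ gives $F(g)F(g^{-1})\ge C^{-2}$. It follows that, for all $g,h\in G$,
\[ F(g)\ge C^{-3}F(gh)F(h^{-1})\ge C^{-5}F(gh)/F(h). \]

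\textsc{Step 3.} By Steps 1 and 2, $w'(u):=w(u)F(\psi(u)^{-1})$ is a weight with constant $C^6$ which agrees with $w$ on loops. Let $Z_n$ be the total $w'$-weight of $I^n$. Splitting loops after $n$ letters and using \eqref{eq:first}, we get
\[ R_s\ge C^{-2}R_s\sum_{u\in I^n}w_s(u)F_s(\psi(u)^{-1}), \]
so $Z_n\le C^2$. Also $Z_n\ge C^{-6}$, since otherwise $(Z_n)$ would decay exponentially by \eqref{eq:weight}, whereas $\sum_n z_n(w)=\infty$. Now set
\[ \mu_{j,k}[u]:=Z_{j+|u|+k}^{-1}\sum_{v\in I^j,\,v'\in I^k}w'(vuv'). \]
Then $\mu_{j,k}[u]\asymp w'(u)$ uniformly. Moreover, $\sum_i\mu_{j,k}[iu]=\mu_{j+1,k}[u]$ and $\sum_i\mu_{j,k}[ui]=\mu_{j,k+1}[u]$, and both series converge uniformly in $j,k$. Taking Banach limits in $k$ and then in $j$, we obtain the marginals of a stationary process with $\mu[u]\asymp w'(u)$. This process has the required properties.
\end{proof}

A quasi-Bernoulli process has no a priori rate of mixing. The following compactness property will serve as a substitute.

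\begin{lemma}\label{lem:compact}
For a quasi-Bernoulli process with constant $C$, the joint law of $\xi_{\le k}$ and $\xi_{>k}$ has a density with values in $[C^{-1},C]$ with respect to the product of their laws. Furthermore, there is a sequence $\eta_m\to0$ such that every bounded function $Z$ of $\xi_{\le k}$ with values in a separable Hilbert space satisfies
\[ \E\big\|\E(Z\mid\xi_{>k})-\E(Z\mid\xi_{k+1},\dots,\xi_{k+m})\big\|^2\le\eta_m\,\E\|Z-\E Z\|^2. \]
\end{lemma}

\begin{proof}
We may take $k=0$. Let $\mu^-$ and $\mu^+$ be the laws of $\xi_{\le0}$ and $\xi_{>0}$. The inequalities \eqref{eq:weight} extend from cylinders to Borel sets, which gives the density $\rho$. Let $\rho_m$ be its conditional expectation, under $\mu^-\times\mu^+$, given the coordinates up to $m$. By martingale convergence, $\eta_m:=\int(\rho-\rho_m)^2\,d(\mu^-\times\mu^+)\to0$. Since $\int\rho\,d\mu^-=\int\rho_m\,d\mu^-=1$, the difference of the two conditional expectations is $\int(Z-\E Z)(\rho-\rho_m)\,d\mu^-$. The claim follows from the Cauchy--Schwarz inequality.
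\end{proof}

\section{Kesten's problem for group extensions}

We fix a quasi-Bernoulli process with constant $C$. The group $G$ acts isometrically on $\ell^2(G)$ from the right by $(f\cdot g)(h):=f(hg^{-1})$. Set $P_nf:=\E(f\cdot\psi_{0,n})$. We use the rotundity of $\ell^2(G)$ in the form of the identities
\begin{equation}\label{eq:rotund}
D_n(f):=\|f\|^2-\|P_nf\|^2=\min_{f'\in\ell^2(G)}\E\|f\cdot\psi_{0,n}-f'\|^2
=\frac12\sum_{u,v\in I^n}\mu[u]\mu[v]\,\|f\cdot\psi(u)-f\cdot\psi(v)\|^2 .
\end{equation}
Cutting a word into $K$ blocks and applying \eqref{eq:weight} would cost a factor $C^K$. The point of the next lemma is that a fixed power of $C$ suffices.

\begin{lemma}\label{lem:scale}
Let $K,m\in\N$ satisfy $C\eta_m\le1/K$, and set $n:=2Km$. For every probability vector $f$ on $G$ there is a probability vector $f'$ with
\[ D_m(f')\le\frac{4C^2}{K}D_n(f)\qquad\text{and}\qquad\|f'\|\ge C^{-2}\|P_nf\|. \]
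\end{lemma}

\begin{proof}
Set $Z_k:=f\cdot\psi_{0,k}$, $M_k:=\E(Z_k\mid\xi_{>k})$ and $a_k:=\E\|M_k\|^2$. For $k\le l$ we have $M_k\cdot\psi_{k,l}=\E(Z_l\mid\xi_{>k})$, and the conditional expectation of this vector given $\xi_{>l}$ is $M_l$. Hence
\begin{equation}\label{eq:pyth}
\E\|M_k\cdot\psi_{k,l}-M_l\|^2=a_k-a_l .
\end{equation}
So $(a_k)$ is non-increasing, with $a_0=\|f\|^2$ and $a_n\ge\|P_nf\|^2$. In particular $a_0-a_n\le D_n(f)$, and there is $k\le n-2m$ with $a_k-a_{k+2m}\le D_n(f)/K$.

By the first part of Lemma \ref{lem:compact}, together with \eqref{eq:rotund} and \eqref{eq:pyth},
\[ C^{-1}D_k(f)\le\E\|Z_k-M_k\|^2=a_0-a_k\le D_n(f). \]
Set $M:=\E(Z_k\mid\xi_{k+1},\dots,\xi_{k+m})$. The second part of that lemma gives $\E\|M_k-M\|^2\le\eta_mD_k(f)\le D_n(f)/K$. For $V:=M\cdot\psi_{k,k+m}$, we conclude from \eqref{eq:pyth} that
\[ \E\|V\cdot\psi_{k+m,k+2m}-M_{k+2m}\|^2\le4D_n(f)/K. \]
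The random variables $V$, $\psi_{k+m,k+2m}$ and $M_{k+2m}$ depend on three consecutive blocks of the process. So their joint law is at least $C^{-2}$ times the product of their laws, and by \eqref{eq:rotund} the left hand side is at least $C^{-2}\,\E D_m(V)$. Therefore some value $f'$ of $V$ satisfies the first inequality.

Every value of $V$ is a probability vector. Finally, $M\ge C^{-1}P_kf$ and $M_k\le CP_kf$ in each coordinate. Hence $\|f'\|^2\ge C^{-2}\|P_kf\|^2\ge C^{-4}a_k\ge C^{-4}\|P_nf\|^2$.
\end{proof}

Iterating the lemma gives the heat kernel bound of Varopoulos, up to an arbitrarily small loss in the exponent.

\begin{proposition}\label{prop:decay}
Assume that $\psi:I^*\to G$ is onto and that $G$ contains a finite symmetric set $S\ni\id$ with $|S^r|\gg r^d$. Then $\sup_gp_n(g)\ll n^{-\alpha}$ for every $0<\alpha<d/2$.
\end{proposition}

\begin{proof}
\textsc{Step 1.} Since $\alpha<d/2$, we can fix an integer $K\ge32C^8$ with
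\begin{equation}\label{eq:K}
2C^3(16C^8/K)^{d/4}\le(2K)^{-\alpha/2}\qquad\text{and}\qquad2^{1-2K}\le(2K)^{-\alpha/2}.
\end{equation}
Let $p$ be the greatest common divisor of the lengths of loops. As $\psi$ is onto, $\psi(u)\mapsto|u|\bmod p$ is a well defined homomorphism on $G$. Each element of its kernel lies in $\psi(I^m)$ for all large multiples $m$ of $p$. After passing to a subgroup of finite index in $\langle S\rangle$, we may therefore fix $m$ such that $S\subset\psi(I^m)$ and $C\eta_l\le1/K$ for all $l\ge m$.

By \eqref{eq:rotund}, there is $\kappa$ with $\|f\cdot g-f\|\le\kappa r\sqrt{D_m(f)}$ for all $f\in\ell^2(G)$ and $g\in S^r$. If $f$ is a probability vector, then the average of $f\cdot g$ over $g\in S^r$ has norm at most $|S^r|^{-1/2}$. So, as in \cite{CS},
\begin{equation}\label{eq:nash}
\|f\|\le\kappa r\sqrt{D_m(f)}+|S^r|^{-1/2}\qquad(r=0,1,2,\dots).
\end{equation}

\textsc{Step 2.} Set $n_j:=(2K)^jm$. We claim that there is $c$ such that, for all $j$ and all probability vectors $f$,
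\begin{equation}\label{eq:alternative}
\|P_{n_j}f\|\ge\|f\|/(2C)\quad\Longrightarrow\quad\|f\|\le c\,n_j^{-\alpha/2}.
\end{equation}
Assume the left hand side. If $j\ge1$, Lemma \ref{lem:scale} provides $f'$ with
\[ \|f'\|\ge\frac{\|f\|}{2C^3},\qquad\frac{D_{n_{j-1}}(f')}{\|f'\|^2}\le\frac{16C^8}{K}\cdot\frac{D_{n_j}(f)}{\|f\|^2}\le\frac12. \]
In particular $\|P_{n_{j-1}}f'\|\ge\|f'\|/(2C)$, so the argument can be repeated. After $j$ steps we arrive at a probability vector $f^*$ with $\|f\|\le(2C^3)^j\|f^*\|$ and $D_m(f^*)\le(16C^8/K)^j\|f^*\|^2$. Apply \eqref{eq:nash} to $f^*$ with $r:=\lfloor(16C^8/K)^{-j/2}/(2\kappa)\rfloor$. This gives
\[ \|f^*\|\le2|S^r|^{-1/2}\ll(r+1)^{-d/2}\ll(16C^8/K)^{jd/4}, \]
and \eqref{eq:alternative} follows from \eqref{eq:K}.

\textsc{Step 3.} By \eqref{eq:weight}, $p_{n+l}\le CP_lp_n$ in each coordinate. Applying \eqref{eq:alternative} to $f=p_n$, we obtain
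\[ \|p_{n+n_j}\|\le\max\big\{\|p_n\|/2,\;Cc\,n_j^{-\alpha/2}\big\}. \]
Using this $2K-1$ times gives $\|p_{n_{j+1}}\|\le\max\{2^{1-2K}\|p_{n_j}\|,\,Cc\,n_j^{-\alpha/2}\}$. By \eqref{eq:K}, the sequence $n_j^{\alpha/2}\|p_{n_j}\|$ is bounded. Since $\|p_{n+l}\|\le C\|p_n\|$, it follows that $\|p_n\|\ll n^{-\alpha/2}$ for all $n$. Finally, $p_{n+l}(g)\le C\|p_n\|\|p_l\|$ by the Cauchy--Schwarz inequality, and we take $l\in\{n,n+1\}$.
\end{proof}

We can now prove Jaerisch's conjecture.

\begin{theorem}\label{theo:main}
A countable group $G$ which admits a recurrent pair is recurrent. In particular, assume that a topologically transitive $G$-extension of a topological Markov chain is recurrent for a potential of bounded distortion. Then every finitely generated subgroup of $G$ is virtually $\Z^d$ with $d\le2$.
\end{theorem}

\begin{proof}
A finitely generated group which is not virtually $\Z^d$ with $d\le2$ satisfies $|S^r|\gg r^3$ for each finite symmetric generating set $S\ni\id$. This is the usual consequence of Gromov's theorem and the Bass--Guivarc'h formula (see \cite[\S3]{Wo}). So if $G$ is not recurrent, Proposition \ref{prop:decay} gives $p_n(\id)\ll n^{-5/4}$ for the process of Proposition \ref{prop:process}. This is a contradiction. The second statement follows from Lemma \ref{lem:induce}.
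\end{proof}

The conclusion is optimal, since a random walk is an extension of a full shift.

\section{Extensions by Schreier graphs}

The loss in Proposition \ref{prop:decay} is harmless for groups, because there is a gap between quadratic and cubic growth. Schreier graphs have no such gap, and we now remove the loss under a stronger assumption.

Let $\mu$ be the law of $(\xi_1,\xi_2,\dots)$ on $I^\N$. We say that the process is \emph{regular} if $\Prob(\xi_0=i\mid\xi_{>0}=x)$ has a positive version $q(i|x)$ with $\sum_iq(i|x)=1$ for all $x$, and there is a summable sequence $(\epsilon_k)_{k\ge0}$ such that
\[ |q(i|x')/q(i|x)-1|\le\epsilon_k\quad\text{whenever the first $k$ letters of $x$ and $x'$ agree.} \]
Extend $q$ to words by $q(iv|x):=q(i|vx)q(v|x)$. Then $q(v|x')\le Cq(v|x)$ for all $v,x,x'$, with $C:=\prod_k(1+\epsilon_k)$. In particular, a regular process is quasi-Bernoulli.

Assume that $G$ has a finite symmetric generating set $S$, with word length $|\cdot|_S$, and that $\psi(I)$ generates $G$ as a group. Let $Y$ be a transitive right $G$-set and $y\in Y$. Then $G$ acts on the real space $\ell^2(Y)$ as before, and we set $\|\nabla f\|:=\max_{g\in S}\|f\cdot g-f\|$. Recall that simple random walk on the Schreier graph of $Y$ is transient if and only if
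\begin{equation}\label{eq:transient}
|f(y)|\ll\|\nabla f\|\qquad\text{for all }f\in\ell^2(Y)
\end{equation}
(see \cite[\S2]{Wo}). The transfer operator acts on bounded functions $U:I^\N\to\ell^2(Y)$ by
\[ \cL U(x):=\sum_{i\in I}q(i|x)\,U(ix)\cdot\psi(i). \]
For $0<s<1$ we consider
\[ U:=\sum_{n\ge0}s^n\cL^n\delta_y,\qquad\bar U:=\int U\,d\mu,\qquad R:=\bar U(y)=\sum_{n\ge0}s^n\,\Prob(y\psi_{0,n}=y)\ge1. \]
Note that $U=\delta_y+s\cL U$, and that $\|U(x)\|$ and $\|\cL U(x)\|$ are at most $1/(1-s)$.

\begin{lemma}\label{lem:energy}
For a regular process we have, uniformly in $s$,
\[ (1-s)\int\|\cL U\|^2d\mu\le2R,\qquad\sup_x\|U(x)-\bar U\|\ll\sqrt R,\qquad\|\nabla\bar U\|\ll\sqrt R. \]
\end{lemma}

\begin{proof}
Define $\sigma\geq0$ by $\sigma(x)^2:=\sum_iq(i|x)\|U(ix)\cdot\psi(i)-\cL U(x)\|^2$. By stationarity, $\int\sigma^2d\mu=\int(\|U\|^2-\|\cL U\|^2)\,d\mu$. Therefore
\[ \int\sigma^2d\mu+(1-s^2)\int\|\cL U\|^2d\mu=\int\big(\|U\|^2-\|U-\delta_y\|^2\big)\,d\mu=2R-1, \]
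which contains the first claim. Since $\sum_iq(i|\cdot)=1$,
\[ \cL U(x)-\cL U(x')=\sum_i\big(q(i|x)-q(i|x')\big)\big(U(ix)\cdot\psi(i)-\cL U(x)\big)+\sum_iq(i|x')\big(U(ix)-U(ix')\big)\cdot\psi(i). \]
So if the first $k$ letters of $x$ and $x'$ agree, then
\[ \|U(x)-U(x')\|\le\epsilon_k\sigma(x)+s\sum_iq(i|x')\|U(ix)-U(ix')\|. \]
We iterate this inequality. The remainder tends to zero because $U$ is bounded and $s<1$. For arbitrary $x,x'$ we obtain
\[ \|U(x)-U(x')\|\le\sum_{k\ge0}\epsilon_k\sum_{v\in I^k}q(v|x')\sigma(vx)\le C\sum_{k\ge0}\epsilon_k\sum_{v\in I^k}q(v|x)\sigma(vx). \]
Integration in $x$ gives $\|\bar U-U(x')\|\le C\sum_k\epsilon_k\int\sigma\,d\mu\ll\sqrt R$, which is the second claim.

Now fix $i\in I$ and choose $x$ with $\sigma(x)^2\le2R$. Then $\|U(ix)\cdot\psi(i)-\cL U(x)\|^2\le2CR/\mu[i]$. Moreover, $\|\cL U(x)-U(x)\|=\|(1-s)\cL U(x)-\delta_y\|\le2$. With the second claim, this gives $\|\bar U\cdot\psi(i)-\bar U\|\ll\sqrt R$, with a constant depending on $i$. The third claim follows, since $S$ lies in the group generated by finitely many $\psi(i)$.
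\end{proof}

We call $\psi$ \emph{centred} if $\E|\psi(\xi_1)|_S^2<\infty$ and $\E\chi(\psi(\xi_1))=0$ for every homomorphism $\chi:G\to\R$. For independent increments, the two parts of the next theorem correspond to the comparison of a walk with its symmetrisation (\cite{BLP}) and to the sector condition for centred walks (compare \cite{Ma}).

\begin{theorem}\label{theo:schreier}
Assume that the process is regular and that $\psi(I)$ generates the finitely generated group $G$. Let $Y$ be a transitive right $G$-set and $y\in Y$.
\begin{enumerate}
\item If $\sum_n\Prob(y\psi_{0,n}=y)=\infty$, then the Schreier graph of $Y$ is recurrent.
\item If $\psi$ is centred, then the converse holds as well.
\end{enumerate}
\end{theorem}

\begin{proof}
If the series diverges, then $R\to\infty$ as $s\to1$. The function $f:=\bar U/R$ satisfies $f(y)=1$ and $\|\nabla f\|\ll R^{-1/2}$, so \eqref{eq:transient} fails.

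For the second part, assume that $R$ remains bounded as $s\to1$. We have to prove \eqref{eq:transient}. Let $f\in\ell^2(Y)$, and set $\beta(g):=\langle\bar U,f-f\cdot g^{-1}\rangle$ and $\Delta:=\|\nabla\bar U\|\|\nabla f\|$. From $\delta_y=(U-\cL U)+(1-s)\cL U$ and stationarity, we get
\begin{equation}\label{eq:three}
f(y)=\int\langle U(x)-\bar U,\,f-f\cdot\psi(x_1)^{-1}\rangle\,d\mu(x)+(1-s)\int\langle\cL U,f\rangle\,d\mu+\E\beta(\psi(\xi_1)).
\end{equation}
By Lemma \ref{lem:energy}, the first term is $O(\sqrt R\,\|\nabla f\|)$ and the second tends to zero as $s\to1$. For the third term, we use the identity
\[ \beta(gh)-\beta(g)-\beta(h)=\langle\bar U\cdot g-\bar U,\,f-f\cdot h^{-1}\rangle. \]
It shows that $|\beta(g_1\cdots g_l)-\sum_j\beta(g_j)|\le l^2\Delta$ for $g_1,\dots,g_l\in S$. The homomorphisms $G\to\R$ form the subspace of $\R^S$ defined by the equations $\sum_jt_{g_j}=0$, one for each relation $g_1\cdots g_l=\id$. Finitely many of these equations suffice, and $(\beta(g))_{g\in S}$ satisfies each of them up to $O(\Delta)$. Hence there is a homomorphism $\chi$ with $|\beta(g)-\chi(g)|\ll|g|_S^2\,\Delta$ for all $g\in G$, where the constant depends only on $G$ and $S$. As $\psi$ is centred, the third term in \eqref{eq:three} is $O(\Delta)=O(\sqrt R\,\|\nabla f\|)$. Letting $s\to1$ proves \eqref{eq:transient}.
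\end{proof}

\section{Applications to negative curvature}

\paragraph{Normal subgroups of divergence type}
Let $\Gamma$ act properly by isometries on a proper geodesic space $(X,d)$. Fix $o\in X$ and set $\ell(g):=d(o,go)$. A subgroup $N$ is of \emph{divergence type} if the abscissa of convergence $\delta(N)$ of $\sum_{g\in N}e^{-t\ell(g)}$ is finite and the series diverges at $t=\delta(N)$. A closed subset of $X$ is \emph{contracting} if there is $\alpha>0$ such that every geodesic at distance at least $\alpha$ from it has a nearest point projection of diameter at most $\alpha$. An element $f\in\Gamma$ is \emph{contracting} if $n\mapsto f^no$ is a quasi-isometric embedding with contracting image.

Assume that $\Gamma$ has a contracting element and is not virtually cyclic, and let $N$ be an infinite normal subgroup. We recall from \cite[\S2]{Co} that $N$ contains a contracting element $f$, and that $f$ lies in a unique maximal virtually cyclic subgroup $E(f)$ of $\Gamma$. The set $A:=E(f)o$ is contracting, with constant $\alpha$ say, and has the following property.
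\begin{itemize}
\item[(a)] If $p,p'$ are projections of $x,x'$ to $A$ and $d(p,p')>\alpha$, then
\[ d(x,x')\ge d(x,p)+d(p,p')+d(p',x')-8\alpha. \]
\end{itemize}
We refer to the $\Gamma$-translates of $A$ as \emph{axes}. The projections $\pi_V$ to the axes satisfy the projection axioms of Bestvina, Bromberg and Fujiwara (see \cite{ACT,AC}). So \cite[Theorem 4.1 and Proposition 2.3]{BBFS} provide a constant $\tau$ and $\Gamma$-invariant numbers $d_V(U,W)$, for axes $U,W\ne V$, which differ from $\diam(\pi_V(U)\cup\pi_V(W))$ by at most $\tau$. Each $d_V$ is symmetric and satisfies the triangle inequality as well as $d_V(U,U)\le\tau$, and the following holds.
\begin{itemize}
\item[(b)] If $d_V(U,W)>\tau$, then $d_W(V,\cdot)=d_W(U,\cdot)$.
\item[(c)] For $K\ge2\tau$ and $U\ne W$, the set $[U,W]:=\{U,W\}\cup\{V:d_V(U,W)>K\}$ is finite. It has a total order from $U$ to $W$ such that $d_{V}(V',V'')=d_{V}(U,W)$ whenever $V'<V<V''$.
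\end{itemize}
Fix an axis $B\ne A$, and choose $K>\alpha+5\tau$ so large that $[A,B]=\{A,B\}$. A \emph{chain} is a sequence of axes $V_0,\dots,V_n$ with $n\geq1$, such that consecutive terms differ and $d_{V_j}(V_{j-1},V_{j+1})>K$ for $0<j<n$. The pairs $(V_{j-1},V_j)$ are its \emph{edges}. The chain is \emph{standard} if $[V_{j-1},V_j]=\{V_{j-1},V_j\}$ for all $j$.

It follows from (b) by induction that the terms of a chain are distinct and that
\begin{equation}\label{eq:chain}
d_{V_j}(V_i,\cdot)=d_{V_j}(V_{j-1},\cdot)\ \text{ for }i<j,\qquad d_{V_j}(V_i,\cdot)=d_{V_j}(V_{j+1},\cdot)\ \text{ for }i>j.
\end{equation}
By (c), a chain is therefore an increasing sequence in $[V_0,V_n]$, and each omitted element of $[V_0,V_n]$ lies in some $[V_{j-1},V_j]$. Conversely, by (b), inserting a further element of $[V_{j-1},V_j]$ between $V_{j-1}$ and $V_j$ gives a chain again. So a standard chain is determined by its endpoints, and every chain can be refined to a standard one. This leads to the following coding by a full shift.

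\begin{lemma}\label{lem:coding}
There are a subset $I\subset\Gamma$, a finite subgroup $E\le\Gamma$ and a finite set $F\subset N$ with the following properties.
\begin{enumerate}
\item The product map $I^*\to\Gamma$ is injective. We identify $I^*$ with its image.
\item The difference $\ell(u)+\ell(v)-\ell(uv)$ is bounded for $u,v\in I^*$.
\item For every $g\in\Gamma$, the set $FgF$ meets $I^*E$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Let $E$ be the stabiliser of the ordered pair $(A,B)$. It preserves the bounded set $\pi_A(B)$ and is therefore finite. Let $\cM$ be the set of $g\in\Gamma$ for which there is a standard chain with first edge $(A,B)$ and last edge $(gA,gB)$. This chain is unique. Let $\nu(g)$ be the number of its edges, other than the first, which are translates of $(A,B)$. Thus $\nu(g)=0$ if and only if $g\in E$.

Being standard is a condition on pairs of adjacent edges. So for $g,h\in\cM$, the chain of $g$ and the $g$-translate of the chain of $h$ combine along their common edge to a standard chain. Hence $gh\in\cM$ and $\nu(gh)=\nu(g)+\nu(h)$. Let $I$ contain one element from each coset $gE$ with $g\in\cM$ and $\nu(g)=1$. If $g\in\cM\setminus E$, then the second translate of $(A,B)$ in its chain is $(iA,iB)$ for a unique $i\in I$. This is the only $i\in I$ with $i^{-1}g\in\cM$. By induction on $\nu$, each $g\in\cM$ has a unique representation $i_1\cdots i_ne$ with $i_j\in I$ and $e\in E$. This proves (1), and shows that $\cM=I^*E$.

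(2) Let $u,v\in I^*$ be non-empty. Then $A$ and $B$ are consecutive interior terms of a chain from $u^{-1}A$ to $vB$. By \eqref{eq:chain}, $d_A(u^{-1}A,vB)>K$ and $d_A(B,vB)\le\tau$. Fix $o'\in B$, and let $p,p'$ be projections of $u^{-1}o$ and $vo'$ to $A$. Then $d(p,p')\ge K-5\tau>\alpha$. Moreover, $p'$ lies within $2\tau$ of $\pi_A(B)$, and hence at bounded distance from $o$. By (a), $d(u^{-1}o,vo')\ge\ell(u)+\ell(v)-O(1)$, which proves (2).

(3) Write $B=\gamma A$. After replacing $f$ by a power, we may assume that $f$ moves each point of $A$ by more than $2K+\tau$. Then $\tilde f:=\gamma f\gamma^{-1}\in N$ does the same on $B$. So $d_A(U,f^{\pm1}U)>2K$ for all $U\ne A$, and $d_B(U,\tilde fU)>2K$ for all $U\ne B$. In particular $fB\ne B$. Replacing $g$ by $fg$ if necessary, we may therefore assume that $gA\ne B$. By the triangle inequality, there are $j,k\in\{0,1\}$ with
\[ d_B(A,\tilde f^jgA)>K\qquad\text{and}\qquad d_A(f^{-k}g^{-1}B,B)>K. \]
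For $h:=\tilde f^jgf^k$, this says that $A,B,hA,hB$ is a chain. Refining it to a standard chain does not affect its first and last edges. Hence $h\in\cM$, and (3) holds with $F:=\{\id,f,\tilde f,\tilde ff\}$.
\end{proof}

\begin{theorem}\label{theo:divergence}
Let $\Gamma$ act properly by isometries on a proper geodesic space, with a contracting element. If $N\lhd\Gamma$ is infinite and of divergence type, then $\Gamma/N$ is recurrent. In particular, if $\Gamma$ is finitely generated, then $\Gamma/N$ is finite, virtually $\Z$ or virtually $\Z^2$.
\end{theorem}

\begin{proof}
If $\Gamma$ is virtually cyclic, then $\Gamma/N$ is finite. Otherwise we apply Lemma \ref{lem:coding}. Let $\psi:\Gamma\to\Gamma/N$ be the quotient map and $G:=\psi(I^*)$. By (3), $G\psi(E)=\Gamma/N$. So for $g\in G$ there is $g'\in G$ with $gg'\in\psi(E)$. As $gg'$ has finite order, $g^{-1}\in G$. Hence $G$ is a subgroup of finite index in $\Gamma/N$.

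Set $\delta:=\delta(N)$. By (2), the functions $w_t(u):=e^{-t\ell(u)}$ with $\delta\le t\le\delta+1$ are weights with a common constant. By (1), $\sum_nz_n(w_t)<\infty$ for $t>\delta$, so $(z_n(w_\delta))$ is bounded by Lemma \ref{lem:limit}. By (3), we can assign to each $g\in N$ a word $u\in FgFE$. Since $\psi(u)\in\psi(E)$, appending one of finitely many words turns $u$ into a loop. The resulting map from $N$ to the set of loops has fibres of bounded size and changes $\ell$ by a bounded amount. Hence $\sum_nz_n(w_\delta)=\infty$, and $(w_\delta,\psi)$ is a recurrent pair for $G$. By Theorem \ref{theo:main}, $G$ is recurrent, and so is $\Gamma/N$.
\end{proof}

All three cases occur for covers of closed hyperbolic surfaces (\cite{Re}).

\paragraph{Ergodicity of the geodesic flow}
Let $M$ be a closed, connected Riemannian manifold of negative sectional curvature. Let $m$ be the equilibrium state of a H\"older continuous function for the geodesic flow on $T^1M$, and assume that $m$ is invariant under the flip $v\mapsto-v$. The Liouville measure and the measure of maximal entropy are examples. For a connected Riemannian cover $\hat M$ of $M$, let $\hat m$ be the lift of $m$ to $T^1\hat M$. By Hopf's alternative (see \cite[Chapter 5]{PPS}), the geodesic flow on $(T^1\hat M,\hat m)$ is either conservative and ergodic, or completely dissipative and not ergodic.

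\begin{theorem}\label{theo:flow}
Let $\hat M$ be a connected, not necessarily normal, Riemannian cover of $M$. The geodesic flow on $T^1\hat M$ is ergodic with respect to $\hat m$ if and only if Brownian motion on $\hat M$ is recurrent.
\end{theorem}

\begin{proof}
Let $G:=\pi_1(M)$, let $H\le G$ be the subgroup corresponding to $\hat M$, and set $Y:=H\backslash G$. By \cite{Bo,BR}, a Markov section with small rectangles represents the flow on $(T^1M,m)$ as a suspension over a transitive subshift of finite type, equipped with the Gibbs measure of a H\"older potential. We induce on one rectangle. The successive first return words form a regular process $(\xi_n)$ over a countable alphabet $I$, and their lengths have an exponential tail.

Fix a lift of the rectangle to the universal cover. An orbit which starts in this lift and follows the word $i\in I$ arrives in its translate by some $\psi(i)\in G$, and $|\psi(i)|_S$ is at most a constant times the length of $i$. The flow on $(T^1\hat M,\hat m)$ is then isomorphic to a suspension over
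\[ I^\Z\times Y\to I^\Z\times Y,\qquad(x,y)\mapsto(\theta x,y\psi(x_1)). \]

We verify the assumptions of Theorem \ref{theo:schreier}. Consider first the cover for which $H$ is the group generated by $\psi(I)$. The fibre over the trivial coset is invariant, and gives a flow invariant set of measure $m(T^1M)$. By Poincar\'e recurrence and Hopf's alternative, this set has full measure. So this cover has degree one, that is, $\psi(I)$ generates $G$. Next, represent a homomorphism $\chi:G\to\R$ by a closed $1$-form $\omega$ on $M$. Then $\chi(\psi_{0,n})$ differs by a bounded amount from the integral of $\omega$ along the corresponding geodesic segment. By the ergodic theorem, $\E\chi(\psi(\xi_1))$ is a multiple of $\int\omega(v)\,dm(v)$, which vanishes by flip invariance. Hence $\psi$ is centred.

Now let $H$ be arbitrary. If the Schreier graph of $Y$ is transient, then $\sum_n\Prob(y\psi_{0,n}=y)<\infty$ for all $y$ by Theorem \ref{theo:schreier}. By the Borel--Cantelli lemma, the flow is then dissipative. If the graph is recurrent, the series diverges for all $y$. Decomposing according to the last visit to $y$ gives
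\[ 1\ge C^{-1}\,\Prob(y\psi_{0,k}\ne y\text{ for all }k\ge1)\sum_n\Prob(y\psi_{0,n}=y). \]
So almost every point of each fibre returns to that fibre, and the flow is conservative. By Hopf's alternative, ergodicity is therefore equivalent to recurrence of the Schreier graph. This graph is roughly isometric to $\hat M$, which has bounded geometry. By Kanai's theorem (\cite{Kan}), it is recurrent if and only if Brownian motion on $\hat M$ is recurrent.
\end{proof}

\end{document}
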